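\documentclass[12pt, leqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Linear Matrix Inequality Representability of Sets is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{\bf Abstract}

Can one tell, from the polynomial inequalities defining a convex set, whether a Linear Matrix Inequality (LMI) represents it? Helton and Vinnikov gave a test, rigid convexity, which settles this in the plane. Recent counterexamples show that their test is not sufficient in high dimension. We prove that no test can replace it. From any Turing machine we compute a rigidly convex set which has an LMI representation if and only if the machine halts. Each of these sets is the projection of a set given by an explicit LMI. It follows that no computable function bounds the size of the smallest LMI representing a set, when one exists.

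\section{The Problem of Recognizing Sets with LMI Representations}

A set $\cC\subset\R^m$ has an {\bf LMI representation} if
$$\cC=\{x: L_0+x_1L_1+\dots+x_mL_m\succeq 0\}$$
for some real symmetric matrices $L_j$. Their size is not prescribed and their entries may be any real numbers. We write $\succeq0$ or PSD for positive semidefinite, and $\succ0$ or PD for positive definite. Complex Hermitian matrices give the same class of sets, since $A+iB$ is PSD exactly when $\left(\begin{smallmatrix}A&-B\\B&A\end{smallmatrix}\right)$ is.

Suppose $\cC$ is handed to us by polynomial inequalities with rational coefficients. Is there a procedure which decides whether $\cC$ has an LMI representation? We show that there is not. The dimension $m$ is part of the input; the case of fixed $m$ is among the questions left open in Section \ref{sec:gen}.

\subsection{Motivation}

The question of which sets have LMI representations is the subject of \cite{HV03}. A polynomial $p$ satisfies the {\bf real zero condition} at $x^0$ if $p(x^0)>0$ and all zeroes of $\mu\mapsto p(x^0+\mu x)$ are real, for every real $x$. The closure of the component of $x^0$ in $\{p>0\}$ is then {\bf rigidly convex}. Helton and Vinnikov proved that a set with interior points which has an LMI representation is rigidly convex, and that the converse holds for $m=2$. They conjectured the converse for every $m$; this became known as the generalized Lax conjecture. By Tarski's theorem the real zero condition can be checked by an algorithm, so the conjecture would have given a complete and effective answer.

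Br\"and\'en \cite{B11} disproved a stronger, determinantal, form of the conjecture. In 2026 Kummer and Netzer \cite{KN26} reported a proof of the conjecture for strictly hyperbolic polynomials, and OpenAI \cite{O26a} gave a counterexample to the general statement, a cone in $\R^{23}$. That cone is the projection of an LMI representable set \cite{O26c}, while other rigidly convex sets are not even such projections \cite{O26b}. So some condition must be added to rigid convexity. Our theorem says that no condition which an algorithm can check will do.

Several of our tools come from earlier work. As we recall it, the example of \cite{O26a} is also built from a PSD matrix of quadratic forms which is not a sum of squares. Obtaining an LMI from Hermitian polynomials on complex points, by means of Stone--Weierstrass and the theorem of Catlin and D'Angelo, is the method of \cite{KN26}. Scalar quotients of squared norms were characterized by Varolin \cite{V08}. The arithmetic form of a computation used in Section \ref{sec:main} is Conway's \cite{C72}, and describing such iterations by functional equations involving roots of unity goes back to Berg and Meinardus \cite{BM94}.

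\section{Solution}
\label{sec:soln}

Here we state the main result, Theorem \ref{thm:main}, and give an exact algebraic criterion for LMI representability within one class of sets, Theorem \ref{thm:crit}. Section \ref{sec:ray} turns the criterion into a problem about linear equations. Section \ref{sec:main} shows that this problem is undecidable.

\subsection{A key class of sets}

A {\bf PSD quadratic map} is a map $Q(y)=\sum_{a,b}y_ay_bQ_{ab}$, with $Q_{ab}=Q_{ba}$ Hermitian $n\times n$ matrices, such that $Q(y)\succeq0$ for all $y\in\R^p$. We call $Q$ {\bf real} if the $Q_{ab}$ are real. For real $Q$ put
$$\cC_Q:=\{(y,Z): Z\succeq Q(y)\},$$
where $Z$ runs over the real symmetric $n\times n$ matrices.

\medskip\noindent{\bf Properties of $\cC_Q$}
\begin{enumerate}
\item $\cC_Q$ is rigidly convex.
\item $\cC_Q$ is the projection of the LMI representable set of $(y,Z,Y)$ with
$$Z\succeq\sum_{a,b}Y_{ab}Q_{ab},\qquad \begin{pmatrix}1&y^T\\y&Y\end{pmatrix}\succeq0.$$
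\item For each $y^0$ the affine map $(y,Z)\mapsto(y+y^0,\ Z+Q(y+y^0)-Q(y))$ carries $\cC_Q$ onto itself.
\end{enumerate}

\noindent{\bf Proofs.}
1. The interior $\{Z\succ Q(y)\}$ is the component of $(0,I)$ in the set where $\det(Z-Q(y))>0$. With $S=Q(y)^{1/2}$,
$$\det\bigl(I+\mu Z-Q(\mu y)\bigr)=\det\left(I+\mu\begin{pmatrix}Z&S\\S&0\end{pmatrix}\right),$$
and this has only real zeroes.

2. Write $Y=yy^T+\sum_jy^j(y^j)^T$. Then $\sum Y_{ab}Q_{ab}=Q(y)+\sum_jQ(y^j)\succeq Q(y)$, with equality for $Y=yy^T$.

3. The map preserves $Z-Q(y)$. \qed

\subsection{Main Theorem}

\begin{theorem}\label{thm:main}
From any Turing machine one can compute a real PSD quadratic map $Q$ with rational coefficients such that $\cC_Q$ has an LMI representation if and only if the machine halts.

Consequently, no algorithm decides whether a given rigidly convex set has an LMI representation.
\end{theorem}

\begin{cor}
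\begin{itemize}
\item[a.] For sets defined by polynomial inequalities over $\mathbb Q$, LMI representability is a complete recursively enumerable problem.
\item[b.] No computable function of the input bounds the size of a smallest LMI representation, over the inputs which have one.
\item[c.] No algorithm decides whether a given projection of an LMI representable set is itself LMI representable.
\item[d.] If ZFC is consistent, there is a rigidly convex set defined over $\mathbb Q$ which has no LMI representation, although ZFC does not prove this.
\end{itemize}
\end{cor}

\noindent{\bf Proof.}
For matrices of one fixed size, the existence of a representation is a first order statement about $\R$, so it is decidable by Tarski's theorem. Together with Theorem \ref{thm:main} this gives a and b. Property 2 gives c. For d, use a machine which searches for a contradiction in ZFC, and apply G\"odel's second theorem. \qed

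\subsection{An Algebraic Criterion}

From now on a {\bf polynomial vector} or {\bf polynomial matrix} on $\C^n$ has entries in $\C[x_1,\dots,x_n]$; no conjugates occur in it. We often {\bf polarize}: a polynomial identity in $x,\bar x$ stays true when $\bar x$ is replaced by an independent variable.

Call a PSD quadratic map $Q$ {\bf factorable} if there are a polynomial vector $v\not\equiv0$ and a polynomial matrix $G$ with
\begin{equation}\label{eq:fact}
|v(x)|^2\;x^*Q(y)x=|G(x)y|^2\qquad\text{for all }x\in\C^n,\ y\in\R^p.
\end{equation}

\begin{theorem}\label{thm:crit}
Let $Q$ be a real PSD quadratic map. Then $\cC_Q$ has an LMI representation if and only if $Q$ is factorable.
\end{theorem}

For $n=1$ both conditions always hold, so we take $n\ge2$.

\subsubsection{Proof that factorability is sufficient}

Let $\mathcal H$ be the span of the vectors $v(x)\otimes x$, $x\in\C^n$. For symmetric $W$ let $E(W)$ be the compression of $I\otimes W$ to $\mathcal H$. Since $v$ is nonzero on a dense subset of $\R^n$, we have $E(W)\succeq0$ if and only if $W\succeq0$.

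Polarizing \eqref{eq:fact} gives
$$(G(x')y)^*\,G(x)y=(v(x')\otimes x')^*\,(I\otimes Q(y))\,(v(x)\otimes x).$$
So every linear relation among the vectors $v(x)\otimes x$ also holds among the vectors $G(x)y$. Hence $v(x)\otimes x\mapsto G(x)y$ defines an operator $F(y)$ on $\mathcal H$. It is linear in $y$ and satisfies $F(y)^*F(y)=E(Q(y))$. By Schur complements,
$$\begin{pmatrix}E(Z)&F(y)^*\\F(y)&I\end{pmatrix}\succeq0\iff E(Z-Q(y))\succeq0\iff Z\succeq Q(y).$$
\qed

\subsubsection{Proof that factorability is necessary}

Let $L(y,Z)=L_0+L'(y)+L''(Z)$ represent $\cC_Q$. By \cite[Lemma 2.3]{HV03} we may take $L$ to be PD at an interior point, and then $L$ is PD exactly on the interior. If $W\succeq0$, then $L''(W)\succeq0$, because $\cC_Q$ contains the ray $\R_+(0,W)$.

Put $M(y)=L(y,Q(y))\succeq0$. By Property 3 we may assume that the rank of $M(y)$ is largest at $y=0$. Write $M$ in blocks $M_{ij}$ relative to $\ker M(0)$ and its orthogonal complement, and let $E(W)$ be the compression of $L''(W)$ to $\ker M(0)$. Near $y=0$ the block $M_{22}$ is PD, so maximality of the rank forces
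$$M_{11}=M_{21}^TM_{22}^{-1}M_{21}.$$
Now $M_{21}(0)=0$, and the quadratic part of $M_{11}$ is $E(Q(y))$. Comparing quadratic terms gives
\begin{equation}\label{eq:sos}
E(Q(y))=F(y)^TF(y)
\end{equation}
with $F$ real and linear in $y$.

For $W\succeq0$ the matrix $L(0,W)=M(0)+L''(W)$ is a sum of two PSD matrices, so its kernel is $\ker E(W)$. Thus $E(I)\succ0$, while $E(W)$ is PSD and singular whenever $W$ is. In particular, $E(W_x)$ is singular for all real $x$, where $W_x=|x|^2I-xx^T$. Choose a real polynomial vector $u\not\equiv0$ with $E(W_x)u(x)=0$.

Fix a real $x\neq0$. A PSD matrix $W$ with $Wx=0$ lies below a multiple of $W_x$, so $E(W)u(x)=0$. By linearity this holds for every symmetric $W$ with $Wx=0$. Hence, for independent real $x,x'$, the functional $W\mapsto u(x')^TE(W)u(x)$ can be written both as $a^TWx$ and as $a'^TWx'$. Then the products of linear forms $a\cdot x$ and $a'\cdot x'$ coincide, so $a$ is a multiple of $x'$. The functional is therefore a multiple of $x'^TWx$.

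To find the multiple take $W=e_1e_1^T$, and put $v=E(e_1e_1^T)^{1/2}u$. We obtain the polynomial identity
$$x_1x_1'\;u(x')^TE(W)u(x)=v(x')^Tv(x)\;x'^TWx .$$
Here $v\not\equiv0$, because $E(I)\succ0$. Now let $x$ be complex, $x'=\bar x$ and $W=Q(y)$. By \eqref{eq:sos} we get \eqref{eq:fact} with $G(x)y=x_1F(y)u(x)$. \qed

\subsubsection{Reduction to Real Maps}

It is easier to construct complex $Q$. The next lemma allows this.

\begin{lemma}\label{lem:real}
Let $Q$ be a PSD quadratic map.
\begin{itemize}
\item[a.] If $Q$ is factorable and $\phi:\C^l\to\C^n$ is polynomial, then
$$|v(\zeta)|^2\,\phi(\zeta)^*Q(y)\phi(\zeta)=|G(\zeta)y|^2$$
for some polynomial $v\not\equiv0$ and $G$ on $\C^l$.
\item[b.] $Q$ is factorable if and only if the real map $Q^{\R}=\left(\begin{smallmatrix}\Re Q&-\Im Q\\ \Im Q&\Re Q\end{smallmatrix}\right)$ is.
\end{itemize}
\end{lemma}

\noindent{\bf Proof.}
a. Substitute $x=\phi(\zeta)+\delta\xi$ in \eqref{eq:fact}, with $\delta$ real and $\xi$ a vector for which $v$ does not become identically zero. Let $\delta^r$ be the lowest power of $\delta$ in $v$. By \eqref{eq:fact} it divides $G$ as well. Cancel it and put $\delta=0$.

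b. A constant unitary matrix takes $Q^\R$ to $Q\oplus\overline Q$. If this is factorable, then so is $Q$, by part a. Conversely, conjugating the coefficients of $v$ and $G$ gives \eqref{eq:fact} for $\overline Q$. The tensor product of the two multipliers then works for $Q\oplus\overline Q$. \qed

\section{Analytic Viewpoint and Examples of Sets with no LMI Representation}
\label{sec:ray}

\subsection{Rayleigh Functions}

A {\bf Rayleigh function} on $\C^k$ is a function
$$\lambda(z)=\frac{u(z)^*\Lambda\,u(z)}{|u(z)|^2},$$
where $u\not\equiv0$ is a polynomial vector and $\Lambda$ is a constant complex matrix. We say that $\lambda$ is {\bf along} $u$. Identities and inequalities between such functions are meant off a proper algebraic subset.

We shall study {\bf systems}
\begin{equation}\label{eq:sys}
\lambda_1a_1(z)+\dots+\lambda_Ja_J(z)=b(z),\qquad z\in\C^k,
\end{equation}
in real unknowns $\lambda_j$. Here $a_j,b:\C^k\to\R^r$ are polynomials in $\Re z,\Im z$ with rational coefficients. A {\bf Rayleigh solution} is a solution by real Rayleigh functions. Complex equations in complex unknowns are included by taking real and imaginary parts.

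Let $X$ be a smooth projective variety with a birational morphism to $\PP^k\supset\C^k$, and let $\overline X$ be the conjugate variety. A {\bf germ} at $\fp\in X$ is an element of the algebraic local ring of $X\times\overline X$ at $(\fp,\bar\fp)$. We view it as a rational function of $z,\bar z$ which is smooth on $X$ near $\fp$.

\medskip\noindent{\bf Rayleigh Properties}
\begin{itemize}
\item[R1.] Finitely many Rayleigh functions can be written along a common $u$. They form a ring, closed under conjugation and under composition with dominant rational maps.
\item[R2.] Let $T$ be a Hermitian matrix of Rayleigh functions with $T\succeq\delta I$, $\delta>0$. Then $|v|^2T=F^*F$ for some polynomial vector $v\not\equiv0$ and polynomial matrix $F$.
\item[R3.] Suppose that for every $\fp\in X$ the system \eqref{eq:sys} is solved by real germs at $\fp$ with $|\lambda_j(\fp)|\le2$. Then it has a Rayleigh solution with $|\lambda_j|\le3$.
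\end{itemize}

The proofs are in Section \ref{sec:app}.

\subsection{From Linear Equations to Convex Sets}

\begin{theorem}\label{thm:sys}
Suppose that at every $z\in\C^k$ the system \eqref{eq:sys} has a solution in numbers $|\lambda_j|\le3$. Then from the system one can compute a PSD quadratic map $Q$, with coefficients in $\mathbb Q(i)$, such that:
\begin{itemize}
\item[a.] if the system has a Rayleigh solution with $|\lambda_j|\le3$, then $Q$ is factorable;
\item[b.] if $Q$ is factorable, then the system has a Rayleigh solution.
\end{itemize}
\end{theorem}

\noindent{\bf Construction.}
Let $d\ge1$ bound the degrees of the $a_j$ and $b$, and put $\mathbf m=(1,z)^{\otimes d}$. Each component of $a_j$ or $b$ equals $\tr(H\mathbf m\mathbf m^*)$ for a Hermitian $H$ over $\mathbb Q(i)$. Let $Y=(Y_1,\dots,Y_r)$ run over $r$-tuples of Hermitian operators on $(\C^{k+1})^{\otimes d}$. We get real linear forms $\hat a_j(Y)$, $\hat b(Y)$ such that, for $c\in\R^r$,
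\begin{equation}\label{eq:hat}
\hat a_j(Y)=c\cdot a_j(z),\quad \hat b(Y)=c\cdot b(z)\qquad\text{when }Y_\alpha=c_\alpha\mathbf m\mathbf m^*\text{ for all }\alpha.
\end{equation}

For $0\neq x\in\C^{k+1}$, let $K_l(x)$ apply the map $\xi\mapsto x\wedge\xi$ in the $l$th tensor factor. Let $\Pi_l$ be the orthogonal projection onto $x$ in that factor, and put $\Pi=\Pi_1\cdots\Pi_d$. Then $K_l(x)$ is linear in $x$, and
$$K_l(x)^*K_l(x)=|x|^2(I-\Pi_l).$$
Write $K(x)Y$ for the vector of all entries of all the matrices $K_l(x)Y_\alpha$.

The real variable of $Q$ is $y=(Y,\eta_1,\dots,\eta_J,\theta)$. Its complex variable is $(x,x')\in\C^{k+1}\oplus\C^{k+1}$. Put
$$g_j=\eta_jx+\hat a_j(Y)x',\qquad g=\bigl(K(x)Y,\ K(x')Y,\ g_1,\dots,g_J,\ \theta x,\ \theta x'\bigr).$$
The vector $g$ is complex linear in $(x,x')$ and real linear in $y$. With $\sigma=\Im(x^*x')$, define $Q$ by
\begin{equation}\label{eq:Q}
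(x,x')^*Q(y)(x,x')=|g|^2+2\varepsilon\,\theta\,\sigma\,\hat b(Y).
\end{equation}
The rational number $\varepsilon>0$ is chosen below.

\medskip\noindent{\bf Proof that $Q$ is PSD, and of a.}
Let $x$ be a nonzero multiple of $(1,z)$, and let $\lambda$ solve \eqref{eq:sys} at $z$. Write $\hat b-\sum\lambda_j\hat a_j$ as $Y\mapsto\sum_\alpha\tr(H_\alpha Y_\alpha)$ with $H_\alpha$ Hermitian. By \eqref{eq:hat} this form vanishes on $(\Pi Y_\alpha\Pi)_\alpha$. Also
$$\tr\bigl(H_\alpha(Y_\alpha-\Pi Y_\alpha\Pi)\bigr)=\Re\tr\bigl((I+\Pi)H_\alpha(I-\Pi)Y_\alpha\bigr),$$
and $I-\Pi=\sum_l\Pi_1\cdots\Pi_{l-1}(I-\Pi_l)$. Therefore
\begin{multline}\label{eq:kos}
|x|^2\,\hat b(Y)=|x|^2\sum_j\lambda_j\hat a_j(Y)\\
+\Re\sum_{\alpha,l}\tr\bigl((I+\Pi)H_\alpha\Pi_1\cdots\Pi_{l-1}K_l(x)^*\cdot K_l(x)Y_\alpha\bigr).
\end{multline}
Add to this the same identity for $x'$, with a solution $\lambda'$ at the corresponding point. Then multiply by $\theta\sigma/(|x|^2+|x'|^2)$.

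We have $\theta\sigma\hat a_j(Y)=\Im\bigl((\theta x)^*g_j\bigr)$. Moreover the entries of $\theta K_l(x)^*$ are linear in the conjugates of the entries of $\theta x$, and likewise for $x'$. So the result has the form
\begin{equation}\label{eq:T}
\theta\,\sigma\,\hat b(Y)=g^*Tg .
\end{equation}
Here $T$ is Hermitian and independent of $y$. Its entries are explicit polynomials in the $\lambda_j,\lambda_j'$ and in the entries of the orthogonal projections onto $x$, onto $x'$ and onto $(x,x')$. So we can compute a rational $\varepsilon>0$ such that $\varepsilon\|T\|\le1/4$ whenever all $|\lambda_j|,|\lambda'_j|\le3$.

With this $\varepsilon$, the form \eqref{eq:Q} equals $g^*(I+2\varepsilon T)g$, and $I+2\varepsilon T\succeq\frac12I$. The pointwise solutions show that \eqref{eq:Q} is nonnegative on a dense set, so $Q$ is PSD. If the solution is Rayleigh, then by R1 so are the entries of $T$. By R2, $|v|^2(I+2\varepsilon T)=F^*F$. Hence $|v|^2$ times \eqref{eq:Q} equals $|Fg|^2$, which proves a. \qed

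\medskip\noindent{\bf Proof of b.}
Apply Lemma \ref{lem:real}a with $x=(1,z)$ and $x'=\omega x$, $\omega\in\C$. We get polynomial vectors in $(z,\omega)$, namely $v\not\equiv0$, $G_1,\dots,G_J$, $G_*$, and $G_0(Y)$ depending linearly on $Y$, such that
\begin{multline}\label{eq:G}
\Bigl|G_0(Y)+\sum_j\eta_jG_j+\theta G_*\Bigr|^2=|v|^2(1+|\omega|^2)\bigl(|K(x)Y|^2+\theta^2|x|^2\bigr)\\
+|v|^2|x|^2\Bigl(\sum_j|\eta_j+\omega\hat a_j(Y)|^2+2\varepsilon\,\theta\,\hat b(Y)\Im\omega\Bigr).
\end{multline}
Fix $z$ and $c$, and take $Y$ as in \eqref{eq:hat}, so that $K(x)Y=0$. For real $\omega$, the right side vanishes when $\theta=0$ and $\eta_j=-\omega\hat a_j(Y)$. Thus
$$G_0(Y)=\omega\sum_j\hat a_j(Y)G_j$$
for real $\omega$. Both sides are polynomials in $\omega$, so this holds for all complex $\omega$.

Now fix a nonreal $\omega$ with $v(\cdot,\omega)\not\equiv0$. Put $\eta_j=-(\Re\omega)\,\hat a_j(Y)$ in \eqref{eq:G} and compare the coefficients of $\theta$. After cancelling $2\Im\omega$ we find
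$$\sum_j\Re(i\,G_*^*G_j)\;c\cdot a_j(z)=\varepsilon|v|^2|x|^2\;c\cdot b(z).$$
Since $c$ is arbitrary, $\lambda_j=\Re(iG_*^*G_j)/(\varepsilon|u|^2)$ solves \eqref{eq:sys}, where $u=v\otimes x$.

Finally, \eqref{eq:G} with $Y=0$ gives $|G_j|^2=|u|^2$ and $|G_*|^2=(1+|\omega|^2)|u|^2$. By polarization, $G_j$ and $G_*$ are constant matrices times $u$. So each $\lambda_j$ is a Rayleigh function along $u$. \qed

\subsection{Examples}

\subsubsection{Example 1}
The equation $z\lambda=\bar z$ on $\C$ has solutions of modulus one at every point. A Rayleigh function of one variable has a limit at $0$, as one sees by dividing $u$ by a power of $z$. So there is no Rayleigh solution. By Theorem \ref{thm:sys}, Lemma \ref{lem:real} and Theorem \ref{thm:crit}, this equation already yields a rigidly convex set with no LMI representation.

\subsubsection{Example 2}
The equation $(1+|z|^2)(\bar z-z/2)\lambda=z^2$ has a continuous solution with $|\lambda|\le1$. Suppose it had a Rayleigh solution along $u$, where we may assume $u(0)\ne0$. Polarize, replacing $\bar z$ by $w$. The denominator $u(\bar w)^*u(z)$ is nonzero near the origin, and $w=z/2$ gives $0=z^2$. So again there is no LMI representation.

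The obstruction here comes from {\it pairs} of points $z,\bar w$ at which $u$ has nearly the same direction. The next section arranges that such pairs exist, for every $u$, exactly when a machine runs forever.

\section{Proof of Theorem \ref{thm:main}}
\label{sec:main}

\subsection{Machines and their Equations}

An {\bf iteration} consists of
\begin{itemize}
\item a modulus $N\ge2$ and a set $I\subset\{0,\dots,N-1\}$;
\item for each $i\in I$, a fraction $\rho_i=p_i/q_i\ge2$ such that $q_i$ divides every integer congruent to $i$ modulo $N$;
\item an integer $n_0\ge3$.
\end{itemize}
If $n_j\equiv i\pmod N$ with $i\in I$, we put $n_{j+1}=\rho_in_j$. If the class of $n_j$ is not in $I$, the iteration {\bf halts}.

From a Turing machine one can compute an iteration which halts if and only if the machine does \cite{C72}. We recall why. The machine can be replaced by one with two counters \cite{M67}. Give each state its own prime $\pi\ge5$, and code state $\pi$ with counter values $c_1,c_2$ by $2^{c_1}3^{c_2}\pi$. Let $N$ be $6$ times the product of the state primes. The class of a code modulo $N$ determines the state and which counters are zero, and so it determines the fraction which performs the next step. Let $I$ consist of the classes of the nonhalting configurations. Multiplying all the fractions by one further large prime makes them at least $2$ and does not disturb the simulation.

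Fix an iteration, and let $k=2+2|I|$. We use two copies of $\C^k$, with coordinates
$$z=\bigl(t,s,(\alpha_i)_{i\in I},(\beta_i)_{i\in I}\bigr),\qquad w=\bigl(t',s',(\alpha_i'),(\beta_i')\bigr).$$
Put
$$A_i=t^2\alpha_i,\qquad B_i=t^2\beta_i,\qquad A_i'=t'^2\alpha_i',\qquad D=st .$$
Let $\Phi(t,t')=\prod_\zeta(t'-\zeta t)$, the product being over the primitive $N$th roots of unity. It has integer coefficients. Consider the following {\bf lists} of polynomials in $(z,w)$:
$$
\begin{array}{ll}
\Gamma_S:& t'-t,\quad s'-ts,\quad A_i'-A_i\ \ (i\in I),\quad \sum_{i\in I}(A_i-B_i)-t^{n_0};\\[4pt]
\Gamma_R:& \Phi(t,t'),\quad t^iA_i'-t'^iA_i\ \ (i\in I);\\[4pt]
\Gamma_i:& t'^{q_i}-t^{p_i},\quad A_i'-B_i\qquad(\text{one list for each }i\in I).
\end{array}
$$
The system attached to the iteration has complex unknowns $\lambda_\Gamma$, $\mu_{\Gamma,\gamma}$, $\nu_1,\dots,\nu_k$. It reads
\begin{equation}\label{eq:mach}
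\begin{aligned}
\sum_\Gamma\lambda_\Gamma+\sum_{l=1}^kz_l\nu_l&=1,\\
D^{2k+1}\lambda_\Gamma&=\sum_{\gamma\in\Gamma}\gamma(z,\bar z)\,\mu_{\Gamma,\gamma}\qquad\text{for each list }\Gamma .
\end{aligned}
\end{equation}

At every $z$ this has a solution bounded by $2$. We name only the nonzero unknowns.
\begin{itemize}
\item[(i)] If some $|z_l|\ge1/2$, take $\nu_l=1/z_l$.
\item[(ii)] If all $|z_l|<1/2$, take $\lambda_{\Gamma_S}=1$, and let the unknown attached to $s'-ts$ be $D^{2k+1}/(\bar s-ts)$, or $0$ if $s=0$. Its modulus is at most $1$, since $|\bar s-ts|\ge|s|/2$.
\end{itemize}

\begin{theorem}\label{thm:halt}
If the iteration does not halt, then \eqref{eq:mach} has no Rayleigh solution. If it halts, then \eqref{eq:mach} has a Rayleigh solution whose real and imaginary parts are bounded by $3$.
\end{theorem}

\noindent{\bf Proof of Theorem \ref{thm:main}.}
Apply Theorem \ref{thm:sys} to \eqref{eq:mach}. By Theorem \ref{thm:halt}, the resulting $Q$ is factorable exactly when the iteration halts. By Lemma \ref{lem:real}b and Theorem \ref{thm:crit}, this happens exactly when $\cC_{Q^\R}$ has an LMI representation. \qed

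\medskip
Both halves of Theorem \ref{thm:halt} use the generating functions
$$f_i(t)=\sum_{j:\,n_j\equiv i}t^{n_j},\qquad f_i^+(t)=\sum_{j:\,n_j\equiv i}t^{\rho_in_j}\qquad(i\in I).$$
They have real coefficients and converge for $|t|<1$. For an $N$th root of unity $\zeta$ we have $f_i(\zeta t)=\zeta^if_i(t)$. Also $f_i(t')$ is a series in $t'^{q_i}$, and it becomes $f_i^+(t)$ when $t'^{q_i}$ is replaced by $t^{p_i}$.

\subsection{The Iteration Does Not Halt}

In this case $\sum_{i\in I}(f_i-f_i^+)=t^{n_0}$. Introduce holomorphic coordinates $(t,s,\xi_1,\dots,\xi_{k-2})$ near the origin of $\C^k$, where the $\xi$'s are the functions $\alpha_i-f_i(t)/t^2$ and $\beta_i-f_i^+(t)/t^2$. They vanish at the origin because $n_0\ge3$. Write $[t,s,\xi]$ for the point with these coordinates.

Suppose there is a Rayleigh solution, along $u$ say. By polarization, \eqref{eq:mach} remains true when $\bar z$ is replaced by $w$ and each unknown by the corresponding quotient
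\begin{equation}\label{eq:pol}
\frac{u(\bar w)^*\Lambda\,u(z)}{u(\bar w)^*u(z)},
\end{equation}
provided the denominator is nonzero.

Expand $u$ as a power series in $(t,s,\xi)$. Keep the terms of least degree in the last variable, among those the terms of least degree in the one before, and so on. One monomial remains; let $u_0\ne0$ be its coefficient. If the variables tend to zero, each faster than every power of its predecessor, then $u$ equals this monomial times $u_0+o(1)$.

Let $\tau\downarrow0$, and put $s=\exp(-\tau^{-1})$, $\xi_j=\exp(-\tau^{-j-1})$ and $z=[\tau,s,\xi]$. With $\zeta=e^{2\pi\sqrt{-1}/N}$, choose
$$w=[\tau,\tau s,\xi]\ \text{ for }\Gamma_S,\qquad w=[\zeta\tau,s,\xi]\ \text{ for }\Gamma_R,\qquad w=[\tau^{\rho_i},s,\xi]\ \text{ for }\Gamma_i .$$
In each case both $u(z)$ and $u(\bar w)$ are nonzero multiples of $u_0+o(1)$. So \eqref{eq:pol} tends to $u_0^*\Lambda u_0/|u_0|^2$, and this limit is the same for all the lists.

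For the $w$ chosen for $\Gamma$, the identities for the $f_i$ show that every $\gamma\in\Gamma$ satisfies $\gamma(z,w)=O(|\xi|)=o(D^{2k+1})$. The second line of \eqref{eq:mach} then shows that the limit of $\lambda_\Gamma$ is $0$. This holds for every $\Gamma$. Since $z\to0$, the first line gives $0=1$, a contradiction. \qed

\subsection{The Iteration Halts}

Let $n_T$ be the last term and $h\notin I$ its class. The $f_i$ and $f_i^+$ are now polynomials. Put $f_h=t^{n_T}$ and $A_h=A_h'=0$, and define the errors
$$U_i=A_i-f_i(t)\quad(i\in I\cup\{h\}),\qquad V_i=B_i-f_i^+(t)\quad(i\in I).$$
The last polynomial in $\Gamma_S$ equals $\sum U_i-\sum V_i$.

Let $M=n_T+N+\sum_ip_i$, and consider the finitely many rational functions
\begin{equation}\label{eq:fns}
U_i/U_l,\qquad U_i/t^j,\qquad V_i/t^j,\qquad s/t^j\qquad(0\le j\le M).
\end{equation}
By Hironaka's theorem \cite{H64} there is a smooth projective variety $X$, with a birational morphism to $\PP^k$, on which all of them become morphisms to $\PP^1$.

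\begin{lemma}\label{lem:key}
Let $\fp\in X$ lie over a point of $\C^k$ with $t=s=0$. Then there are a list $\Gamma$ and a constant $C$ such that
$$|D(z)|\le C\max_{\gamma\in\Gamma}|\gamma(z,w)|$$
whenever $z$ and $\bar w$ are near $\fp$ in $X$.
\end{lemma}

\noindent{\bf Proof.}
Suppose not. Then for each list $\Gamma$ there is a sequence of pairs $(z,w)$ with $z\to\fp$, $\bar w\to\fp$ and $\gamma(z,w)=o(D)$ for all $\gamma\in\Gamma$. Call it the $\Gamma$-sequence. We may take its points outside any given proper subvariety. Every function $\psi$ in \eqref{eq:fns} has real coefficients, so along each of the sequences
$$\psi(z)\to\psi(\fp),\qquad \psi(w)\to\overline{\psi(\fp)}.$$

{\it Step 1. $D=o(t^M)$ as $z\to\fp$.}
Along the $\Gamma_S$-sequence, $t'/t\to1$ and $s'/(ts)\to1$. Hence
$$s'/t'^{\,j+1}=(1+o(1))\,s/t^j .$$
Since $s$ vanishes at $\fp$, induction on $j$ shows that $s/t^j$ vanishes at $\fp$ for all $j\le M$.

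{\it Step 2. One error dominates the others.}
Choose $l$ so that all the values $c_i=(U_i/U_l)(\fp)$ are finite. (Take an $l$ for which $|U_l|$ is largest infinitely often along a sequence tending to $\fp$.) Since $U_h=-t^{n_T}$, we have $t^{n_T}=O(U_l)$ near $\fp$. By Step 1, $D/t^N=o(U_l)$.

Along the $\Gamma_S$-sequence, $U_i(w)=U_i(z)+o(D)$. Hence $\bar c_i=c_i$.

Along the $\Gamma_R$-sequence, all the factors of $\Phi(t,t')$ except the smallest are bounded below by a constant times $|t|$. So on a subsequence $t'/t=\zeta+o(D/t^N)$ for one primitive root $\zeta$. The other members of $\Gamma_R$ then give $A_i'=\zeta^iA_i+o(D/t^N)$, and therefore
$$U_i(w)=\zeta^iU_i(z)+o(U_l(z)).$$
Hence $\bar c_i=\zeta^{i-l}c_i$.

The two relations force $c_i=0$ for $i\ne l$. Thus $\sum U_i=(1+o(1))U_l$ as $z\to\fp$.

{\it Step 3. The errors $V_i$ are smaller.}
Let $e\le M$ be the largest integer for which $U_l/t^e$ vanishes at $\fp$. Since $U_l=O(t^2)$ and $t^{n_T}=O(U_l)$, we have $1\le e<n_T$. Every $U_i/t^e$ vanishes at $\fp$, and
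\begin{equation}\label{eq:low}
t^{e+1}=O(U_l)\quad\text{near }\fp .
\end{equation}
Along the $\Gamma_i$-sequence, $t'^{q_i}=t^{p_i}+o(D)$. So $f_i(t')=f_i^+(t)+o(D)$, and by Step 1, $t'=O(t^2)$. Consequently
$$V_i(z)=U_i(w)+o(D)=o(t'^{\,e})+o(t^M)=o(t^{e+1}).$$
Thus $V_i/t^{e+1}$ vanishes at $\fp$, for every $i\in I$.

Finally, along the $\Gamma_S$-sequence,
$$(1+o(1))U_l=\sum U_i=\sum V_i+o(D)=o(t^{e+1}).$$
This contradicts \eqref{eq:low}. \qed

\medskip
We finish the proof of Theorem \ref{thm:halt} by checking the hypothesis of R3. It is enough to solve \eqref{eq:mach} at each $\fp\in X$ by complex germs whose values at $\fp$ have modulus at most $2$. There are four cases.

1. If $\fp$ lies over a point at infinity, or over a point with some $|z_l|\ge1/2$, use (i). At infinity, choose an $l$ whose homogeneous coordinate is nonzero; then $1/z_l$ is regular and vanishes at $\fp$.

In the other cases $\fp$ lies over a point with all $|z_l|<1/2$.

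2. If $s\ne0$ at $\fp$, use (ii).

3. If $s=0$ and $t\neq0$ at $\fp$, then one of $\bar t-t$ and $\Phi(t,\bar t)$ is nonzero there, because $\Phi(1,1)\ne0$. Call it $\gamma$, and call its list $\Gamma$. Take $\lambda_\Gamma=1$ and $\mu_{\Gamma,\gamma}=D^{2k+1}/\gamma$, which vanishes at $\fp$.

4. If $s=t=0$ at $\fp$, take $\Gamma$ from Lemma \ref{lem:key}. We use the theorem of Brian\c con and Skoda \cite{BS74}:
\begin{quote}
{\it If $f,g_1,\dots,g_r$ are holomorphic near a point of a complex manifold of dimension $q$, and $|f|\le C\max|g_j|$, then $f^q$ lies in the ideal generated by the $g_j$ in the analytic local ring.}
\end{quote}
Applied to $X\times\overline X$ at $(\fp,\bar\fp)$, it gives $D^{2k}=\sum_{\gamma\in\Gamma}\gamma\kappa_\gamma$. The analytic local ring is faithfully flat over the algebraic one, so we may take the $\kappa_\gamma$ to be germs in our sense. Take $\lambda_\Gamma=1$ and $\mu_{\Gamma,\gamma}=D\kappa_\gamma$. The extra factor $D$ makes $\mu_{\Gamma,\gamma}$ vanish at $\fp$.

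Now R3 gives the required solution. \qed

\medskip
The variety $X$ depends on the length of the computation, but the bound $3$ does not. This is why $\varepsilon$, and with it the set $\cC_{Q^\R}$, can be written down without knowing whether the machine halts.

\section{Generalizations}
\label{sec:gen}

We mention two questions which our proof does not answer.

\subsection{Fixed Dimension}
The dimension of our sets grows with the machine. For $m=2$ the problem is decidable by \cite{HV03}.

\medskip\noindent{\bf Question.}
{\it Is there a fixed $m$ for which LMI representability of subsets of $\R^m$ is undecidable?}

\subsection{Determinantal Representations}
The determinant of an LMI representing $\cC$ may have factors which do not vanish anywhere on the boundary of $\cC$. One can forbid such factors, as in \cite{B11}.

\medskip\noindent{\bf Question.}
{\it Is it decidable whether some power of a given real zero polynomial equals $\det(I+x_1L_1+\dots+x_mL_m)$ with real symmetric $L_j$?}

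\section{Appendix: Proofs of the Rayleigh Properties}
\label{sec:app}

\noindent{\bf Proof of R1.}
A function along $u$ is also along $u\otimes u'$, with matrix $\Lambda\otimes I$. Products correspond to $\Lambda\otimes\Lambda'$, and conjugation to $\Lambda^*$. After composing with a dominant rational map, multiply $u$ by a common denominator. \qed

\medskip\noindent{\bf Proof of R2.}
We use the theorem of Catlin and D'Angelo \cite{CD97}, whose scalar case is due to Quillen \cite{Q68}:
\begin{quote}
{\it Let $H(u)$ be a Hermitian matrix of polynomials of bidegree $(e,e)$ in $(u,\bar u)$ which is PD for all $u\neq0$. Then $|u|^{2q}H(u)=F(u)^*F(u)$ for some $q$ and some polynomial matrix $F$.}
\end{quote}
Write $T(z)=H_0(u(z))/|u(z)|^2$ with $H_0$ Hermitian of bidegree $(1,1)$. Let $\mathcal V$ be the Zariski closure of the image of $u$ in projective space. The image is also dense in $\mathcal V$ in the ordinary topology, so $H_0$ is PD on $\mathcal V$. Choose forms $\varphi_l$ of one degree $e\geq1$ whose common zero set is $\mathcal V$. By compactness,
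$$H=|u|^{2e-2}H_0+C\sum_l|\varphi_l|^2\,I$$
is PD for all $u\ne0$ once $C$ is large. Apply the theorem and substitute $u=u(z)$. This gives R2 with $v=u^{\otimes(q+e)}$. \qed

\medskip\noindent{\bf Proof of R3.}
Embed $X$ in a projective space. On a dense open subset of $\C^k$ the embedding is given by a polynomial vector $u$. Let $\mathcal A$ be the algebra of real functions on $X$ generated by the real and imaginary parts of the $u_a\bar u_b/|u|^2$. Its elements are Rayleigh functions, and by Stone--Weierstrass it is dense in the continuous real functions on $X$.

A germ at $\fp$ is a quotient of bihomogeneous polynomials in $(u,\bar u)$ whose denominator is nonzero at $\fp$. So the solution at $\fp$ can be written $f^\fp/e^\fp$, with $f^\fp\in\mathcal A^J$, $e^\fp\in\mathcal A$ and $e^\fp(\fp)>0$. Then
$$\sum_jf_j^\fp a_j=e^\fp b$$
identically. On a neighborhood of $\fp$ we have $e^\fp>0$ and $|f_j^\fp/e^\fp|<5/2$.

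Cover $X$ by finitely many of these neighborhoods, and take a subordinate partition of unity $\chi_\fp$. Approximate $(\chi_\fp/e^\fp)^{1/2}$ uniformly by $h_\fp\in\mathcal A$, and put
$$e=\sum h_\fp^2\,e^\fp,\qquad f=\sum h_\fp^2\,f^\fp .$$
Then $\sum f_ja_j=eb$. Moreover $e$ is close to $1$, and $f$ is close to $\sum\chi_\fp f^\fp/e^\fp$. So we can arrange that $e\ge1/2$ and $|f_j/e|\le3$.

It remains to see that $1/e$ is a Rayleigh function. By R2, $|v|^2(4e-1)=|F|^2$ for some $v$ and $F$. Hence
$$1/e=4|v|^2/(|v|^2+|F|^2),$$
which is a Rayleigh function along $(v,F)$. \qed

\end{document}
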